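\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{coro}[teor]{Corollary}
\newtheorem{defi}[teor]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Def}{Def}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\bX}{\mathbf X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ex}{\mathrm{ex}}

\begin{document}

\title[Taylor Relaxation and Chaotic Field Lines]{Taylor Relaxation and Chaotic Field Lines in Three-Dimensional Magnetohydrodynamics}
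\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Taylor's theory predicts that a weakly resistive plasma settles in the state of least energy compatible with its magnetic helicity. We study this prediction for Leray--Hopf solutions of the MHD equations on a closed three-manifold, when the resistivity $\varepsilon$ is much smaller than the viscosity $\nu$. Suppose that the curl eigenvalue of least modulus is simple and has an Anosov eigenfield. We prove that every solution below a sharp energy threshold then relaxes completely: after a time $T/\varepsilon$, with $T$ finite and independent of $\varepsilon$, its distance to the Taylor state tends to zero with $\varepsilon/\nu$. For suitable metrics, the initial energy can be any given multiple of the minimum while the loss of helicity is arbitrarily small. On an arbitrary manifold we compute the exact rate of relaxation near the Taylor states. When the eigenvalue is simple and the first Betti number vanishes, this rate is infinite if and only if the field lines are ergodic. The main tool is a rigidity estimate for $H^1$ steady Euler flows near an Anosov field.
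\end{abstract}
\maketitle

{\footnotesize\textbf{Key words:} Magnetic Relaxation, Taylor States, Magnetohydrodynamics, Effective Dynamics, Anosov Flows.

\smallskip
\textbf{Mathematics Subject Classification (MSC2020):} 35Q35 (main), 76W05, 35B40, 35B25, 37D20 (secondary).}

\tableofcontents

\section{Introduction}

The subject of this article is the incompressible magnetohydrodynamic (MHD) system
\begin{equation}\label{eq:MHD}
\begin{cases}
\partial_t u+\nabla_u u+\nabla p=2\nu\dv\Def u+\curl B\times B,\\
\partial_t B=\curl(u\times B)-\e\curl\curl B,\\
\dv u=\dv B=0,
\end{cases}
\end{equation}
posed on a closed, connected, oriented Riemannian three-manifold $(M,g)$. Here $u$ is the velocity, $B$ is the magnetic field and $\Def u$ is the symmetric part of $\nabla u$. We always take $0<\nu\le1$, and we are interested in large magnetic Prandtl numbers, that is, in the limit $\e/\nu\to0^+$.

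The energy and the magnetic helicity,
\[
E=\int_M |u|^2+|B|^2\qquad\text{and}\qquad \cH=\int_M A\cdot B,\quad\text{where }\curl A=B,
\]
satisfy $E\ge\lambda\cH$, where $\lambda$ is the least positive eigenvalue of $\curl$. Equality holds exactly when $u=0$ and
\begin{equation}\label{eq:Taylor}
\curl B=\lambda B,
\end{equation}
see \cite{Woltjer,AK}. The non-zero solutions of \eqref{eq:Taylor} are the \emph{Taylor states}. The theory of J.~B.~Taylor \cite{Taylor74,Taylor86} makes two assertions about a plasma of small resistivity. The first is that $\cH$ is almost conserved. This is a theorem \cite{Berger,FL}. The second is that no other constraint survives, so that the field does reach a Taylor state. This is far from evident, because in ideal MHD each region enclosed by a magnetic surface has a conserved helicity of its own \cite{Moffatt69}.

Cobb, S\'anchez-Sim\'on del Pino and Vel\'azquez \cite{CSV} examined relaxation in a one-dimensional model of Moffatt \cite{Moffatt15}. They showed that the field first becomes force-free. On times of order $1/\e$ it then travels through an infinite-dimensional family of force-free fields, following an effective equation that can blow up. These fields are in general not Taylor states, and it is stressed in \cite{CSV} that the occurrence of relaxation in Taylor's sense is an open problem. We take up this problem for the three-dimensional system \eqref{eq:MHD}, on the same time scale and without symmetry assumptions.

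Most rigorous work on relaxation concerns the case $\e=0$. It includes results on Moffatt's relaxation equations \cite{BFV} and on a Voigt regularization \cite{CP}, families of solutions converging to a prescribed small equilibrium \cite{CL}, and topological obstructions \cite{EP25}. Convex integration gives weak solutions of ideal MHD that lose energy and keep their helicity \cite{FLS}. Non-resistive limits of Leray--Hopf solutions are studied in \cite{LM}. To our knowledge, no previous result shows that all solutions issued from an open set of data reach a Taylor state, as $\e\to0$, within a time $O(1/\e)$.

\subsection{Setting of the Problem}\label{ss:setting}

We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and scalar product of $L^2$. Let $L^2_\ex$ be the closure in $L^2$ of the curls of smooth fields, and let $H^1_\ex=L^2_\ex\cap H^1$. On $L^2_\ex$, the operator $\curl$ is self-adjoint with domain $H^1_\ex$ and has a compact inverse. We fix an orthonormal basis of eigenfields, $\curl e_k=\mu_ke_k$. There are infinitely many eigenvalues of each sign \cite{Bar19}. Let $\lambda<\lambda_2$ be the two smallest distinct positive ones, and set
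\[
\cT=\ker(\curl-\lambda),\qquad \lambda_*=\min\{|\mu_k|:\mu_k\neq\lambda\}.
\]
We only consider positive helicity, since its sign changes with the orientation.

Let $L^2_\sigma$ be the space of divergence-free fields orthogonal to the Killing fields. On a flat torus this is the usual condition of zero mean. Korn's inequality $\|u\|_{H^1}\le C\|\Def u\|$ holds on $L^2_\sigma\cap H^1$.

\begin{defi}
A Leray--Hopf solution is a weakly continuous map $(u,B):[0,\infty)\to L^2_\sigma\times L^2_\ex$ that belongs to $L^2(0,\infty;H^1)$, solves \eqref{eq:MHD} in the sense of distributions, and satisfies
\begin{equation}\label{eq:energy}
E(t)+\int_s^t\big(4\nu\|\Def u\|^2+2\e\|\curl B\|^2\big)\le E(s)\qquad\text{for all }t\ge s,
\end{equation}
for $s=0$ and for almost every $s>0$.
\end{defi}

The Galerkin method provides at least one such solution for every datum in $L^2_\sigma\times L^2_\ex$, as in the Euclidean case \cite{ST}. Our results apply to all of them.

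\subsection{Main Ideas and Statement of the Results}

We first describe the argument informally.

\medskip
\textbf{The excess energy.} Write $B=\sum c_ke_k=X+b$, with $X\in\cT$ and $b\perp\cT$, and define
\[
Q(B)=\sum_k\Big(1-\frac\lambda{\mu_k}\Big)c_k^2,\qquad D(B)=\sum_k\mu_k(\mu_k-\lambda)c_k^2 .
\]
These quadratic forms depend only on $b$. They are comparable to $\|b\|^2$ and $\|b\|_{H^1}^2$ respectively, and $D\ge\lambda_*^2Q$. The distance to the Taylor states is measured by the \emph{excess energy}
\[
\cE=E-\lambda\cH=\|u\|^2+Q(B).
\]
In the slow time $\tau=\e t$ it satisfies $\partial_\tau\cE\le-2D(B)$.

\medskip
\textbf{The resistive time scale.} When $\e\ll\nu$, viscosity stops the fluid long before resistivity acts. Unless $\cE$ is already falling quickly, $B$ must then be close to an \emph{equilibrium}, by which we mean a field in $H^1_\ex$ such that $\curl B\times B$ is a gradient. The decay rate of $\cE$ is therefore governed by the quotient $D/Q$ on equilibria alone.

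\medskip
\textbf{Linearized equilibria.} At a Taylor state $X$ the linearized equilibria form the space
\[
\cK(X)=\{b\in H^1_\ex:\ b\perp\cT,\ (\curl b-\lambda b)\times X\text{ is a gradient}\},
\]
and we set
\begin{equation}\label{eq:Lambda}
\Lambda=\inf\{D(b):\ X\in\cT\setminus\{0\},\ b\in\cK(X),\ Q(b)=1\}\in(0,\infty].
\end{equation}
First integrals of $X$ produce elements of $\cK(X)$, while $\cK(X)=\{0\}$ if the flow of $X$ is ergodic.

\medskip
\textbf{Nonlinear rigidity.} If $X$ is Anosov, we show that equilibria obey the stronger bound $D\ge c\,Q^{5/6}\cH^{1/6}$. The resulting inequality $\partial_\tau\cE\le-c\,\cE^{5/6}$ drives $\cE$ to zero in finite time. The difficulty is that we control equilibria only in $H^1$. Such fields need not be continuous, so the stability theory of Anosov flows does not apply to them.

\medskip
\textbf{Statement of the results.} Our first two theorems involve the following hypothesis on $(M,g)$:
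\begin{equation}\label{A}\tag{A}
\lambda\text{ is simple},\qquad\lambda_*>\lambda,\qquad\text{the flow of a Taylor state is Anosov.}
\end{equation}

\begin{teor}[see Section \ref{sec:complete}]\label{t:main}
Assume \eqref{A}. There is a constant $C=C(M,g)$ with the following property. Let $(u_0,B_0)\in L^2_\sigma\times L^2_\ex$ have energy $E_0$ and helicity $\cH_0$ with $E_0<\lambda_2\cH_0$, and set
\[
T=C\left(\frac{E_0-\lambda\cH_0}{\lambda_2\cH_0-E_0}\right)^{1/6}.
\]
Then, uniformly over all Leray--Hopf solutions with this datum,
\begin{equation}\label{eq:conv}
\sup_{\tau\ge T}\ e^{\lambda^2\tau}\Big(\|u(\tau/\e)\|+\big\|B(\tau/\e)-e^{-\lambda^2(\tau-T)}X_T\big\|\Big)\longrightarrow0\qquad\text{as }\e/\nu\to0,
\end{equation}
where $X_T$ is the Taylor state with helicity $\cH(T/\e)$ and $\la X_T,B_0\ra>0$. Moreover,
\begin{equation}\label{eq:helT}
\big|\cH(T/\e)-e^{-2\lambda^2T}\cH_0\big|\le3\sqrt T\,(E_0-\lambda\cH_0).
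\end{equation}
\end{teor}

After the time $T$, the effective dynamics is thus the Ohmic decay of a Taylor state. The threshold is sharp: an eigenfield $B_0$ with eigenvalue $\lambda_2$ has $E_0=\lambda_2\cH_0$ and gives the solution $(0,e^{-\lambda_2^2\e t}B_0)$, which never relaxes.

Neither diffusion nor fluid motion could produce \eqref{eq:conv} alone. If $u$ is dropped from the induction equation and $B_0\notin\cT$, then $Q(B(\tau/\e))$ is positive and independent of $\e$. If $\e=0$, a smooth field that initially vanishes on a ball keeps vanishing on a set of the same volume. It then stays away from the Taylor states of its helicity, which have no zeros.

The time $T$ and the loss of helicity are small when the initial excess energy is small. The next result shows that \eqref{A} is a robust hypothesis, and that the loss can also be small for large data. It applies to unit tangent bundles of hyperbolic surfaces and to the hyperbolic three-manifolds of \cite{FoH}.

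\begin{teor}[see Section \ref{sec:metrics}]\label{t:large}
Let $M$ carry a contact form $\alpha$ whose Reeb flow is Anosov, and orient $M$ by $\alpha\wedge d\alpha$.
\begin{enumerate}
\item The metrics satisfying \eqref{A} form a non-empty open set in the $C^\infty$ topology.
\item Given $N\ge1$ and $\theta>0$, there are such a metric and a time $T>0$ such that, for every datum with $0<E_0\le N\lambda\cH_0$, the convergence \eqref{eq:conv} holds and $|\cH(t)-\cH_0|\le\theta\cH_0$ for $0\le t\le T/\e$.
\end{enumerate}
\end{teor}

Our last result holds for any geometry and shows that some chaos in the field lines is necessary.

\begin{teor}[see Section \ref{sec:rate}]\label{t:rate}
Let $(M,g)$ be arbitrary and fix $\tau>0$. Let $\rho(r,\nu,\e)$ be the supremum of $\cE(\tau/\e)/\cE(0)$ over all Leray--Hopf solutions with $\cH(0)=1$ and $0<\cE(0)\le r$.
\begin{enumerate}
\item We have $\rho(r,\nu,\e)\to e^{-2\Lambda\tau}$ when $r\to0$ and $\e/\nu\to0$, at any relative rate.
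\item If every Taylor state is ergodic, then $\Lambda=\infty$. If some Taylor state has more than $\dim\cT+b_1(M)$ disjoint invariant sets of positive volume, then $\Lambda<\infty$.
\end{enumerate}
In particular, if $\lambda$ is simple and the Betti number $b_1(M)$ vanishes, the limit of $\rho$ is zero if and only if the Taylor state is ergodic.
\end{teor}

The eigenvalue $\lambda$ is simple for generic metrics \cite{EP12}. On the torus $(\R/2\pi\mathbb Z)^3$, the Taylor state $(0,\sin x_1,\cos x_1)$ has the first integral $x_1$, so $\Lambda<\infty$. This is the geometry of the model in \cite{CSV}. On the other hand, Katok's ergodic Reeb flows \cite{Katok} and Proposition \ref{p:metrics} give metrics on $S^3$ with $\Lambda=\infty$. A counterpart of Theorem \ref{t:main} on the flat torus, for fields with non-zero mean, is given in Proposition \ref{p:torus}.

\medskip
Several ideas in the proofs come from earlier work. The principle that chaotic equilibria should be curl eigenfields goes back to Arnold \cite{AK} and is familiar in plasma physics. Enciso, Kepplinger and Peralta-Salas \cite{EKP} used it to prove that an Anosov eigenfield with simple eigenvalue is isolated in $C^1$, up to multiples, among smooth steady Euler flows. That is the closest precedent of our rigidity estimate. The reduction to equilibria is a nonlinear relative of the compactness arguments for passive scalars in \cite{BHN,CKRZ}. The sources of the other tools are indicated where we use them.

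\subsection{Organization of the Paper and Notation}

Section \ref{sec:balance} collects the balance laws. In Section \ref{sec:rate} we relate the decay of $\cE$ to the equilibria and prove Theorem \ref{t:rate}. Section \ref{sec:rigidity} contains the rigidity estimate. Theorems \ref{t:main} and \ref{t:large} are proved in Sections \ref{sec:complete} and \ref{sec:metrics}, and Section \ref{sec:end} discusses what remains open.

\subsubsection{Notation, Conventions and Definitions}
\begin{itemize}
\item The positive constants $c,C$ never depend on $\e$ or $\nu$. We write $Q(\cdot,\cdot)$ and $D(\cdot,\cdot)$ for the bilinear forms of $Q$ and $D$, and $\cH(B)=\sum c_k^2/\mu_k$. The mean of a function $f$ is $\bar f$.
\item A vector field $X$ acts on functions by $Xf=X\cdot\nabla f$, and its flow is $\Phi_t$. A smooth field without zeros is \emph{Anosov} if there is a continuous invariant splitting $TM=\R X\oplus E^s\oplus E^u$ such that $d\Phi_t|_{E^s}$ and $d\Phi_{-t}|_{E^u}$ have norm at most $Ce^{-ct}$ for $t\ge0$. This condition is open in $C^1$, and smooth volume-preserving Anosov flows are ergodic \cite{FiH}.
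\item $S^m=S^m_{1,0}$ and $\Psi^m$ are the usual classes of symbols and pseudodifferential operators. We use their calculus and the boundedness of $\Psi^0$ on $L^q$ for $1<q<\infty$. We also use the sharp G\aa rding inequality: if an operator $P\in\Psi^m$ has a non-negative symbol modulo $S^{m-1}$, then $\operatorname{Re}\la Pf,f\ra\ge-C\|f\|^2_{H^{(m-1)/2}}$, with $C$ uniform on bounded families \cite[Theorem 18.1.14]{Hormander}.
\end{itemize}

\section{The Balance of Energy and Helicity}\label{sec:balance}

In this section $(u,B)$ is a Leray--Hopf solution. Testing the induction equation with $e_k$ gives
\begin{equation}\label{eq:ck}
c_k'=\mu_k\la u\times B,e_k\ra-\e\mu_k^2c_k .
\end{equation}
We multiply by $2c_k/\mu_k$, integrate in time and sum over $k$. This is legitimate because $u\times B\in L^1_tL^2_x$ and $B\in L^\infty_tL^2_x\cap L^2_tH^1_x$. Since $\la u\times B,B\ra=0$, the helicity is absolutely continuous and
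\begin{equation}\label{eq:hel}
\cH'=-2\e\sum_k\mu_kc_k^2.
\end{equation}
Combining this with \eqref{eq:energy}, we obtain
\begin{equation}\label{eq:excess}
\cE(t)+\int_s^t\big(4\nu\|\Def u\|^2+2\e D(B)\big)\le\cE(s)
\end{equation}
for every $s$ that is admissible in \eqref{eq:energy} and every $t\ge s$.

To avoid exceptional times, we replace $\cE(t)$ from now on by the infimum of $\cE(s)$ over the admissible $s\le t$. This changes $\cE$ only at the non-admissible times, where it can only increase, and \eqref{eq:excess} now holds for all $0\le s\le t$. In particular $\|u(t)\|^2+Q(B(t))\le\cE(t)$ for every $t$, with equality almost everywhere.

The first lemma is a variant of Berger's bound \cite{Berger}.

\begin{lemma}\label{l:hel}
For all $0\le s\le t$,
\[
\big|\cH(t)-e^{-2\lambda^2\e(t-s)}\cH(s)\big|\le(1+\lambda/\lambda_*)\sqrt{2\e(t-s)}\;\cE(s).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:hel} and the Cauchy--Schwarz inequality,
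\[
|\cH'+2\e\lambda^2\cH|=2\e\Big|\sum_k\Big(1+\frac\lambda{\mu_k}\Big)\mu_k\Big(1-\frac\lambda{\mu_k}\Big)c_k^2\Big|\le2\e\Big(1+\frac\lambda{\lambda_*}\Big)\sqrt{Q(B)D(B)}.
\]
We integrate, using $Q(B)\le\cE(s)$ and $2\e\int_s^tD(B)\le\cE(s)$.
\end{proof}

The second lemma is a form of selective decay \cite{MM}. It involves the quantity
\[
Z=\gamma\cH-\cE,\qquad\gamma=\lambda_2-\lambda,
\]
which equals $\lambda_2\cH-E$ at $t=0$ and at almost every time.

\begin{lemma}\label{l:cone}
Assume that $\lambda_*>\lambda$ and that $\e/\nu$ is small enough, depending only on $(M,g)$. Then $e^{2\lambda_*^2\e t}\cE(t)$ is non-increasing and $e^{2\lambda^2\e t}Z(t)$ is non-decreasing.
\end{lemma}

\begin{proof}
By Korn's inequality we may assume $4\nu\|\Def u\|^2\ge2\e\lambda_*^2\|u\|^2$. As $D\ge\lambda_*^2Q$, inequality \eqref{eq:excess} gives $\cE(t)+2\e\lambda_*^2\int_s^t\cE\le\cE(s)$ for all $s\le t$.

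Next, if $\mu_k\ne\lambda$, then $1-\lambda_2/\mu_k\ge0$ and $\mu_k^2\ge\lambda^2$. Hence \eqref{eq:hel} and \eqref{eq:excess} give
\[
Z(t)-Z(s)\ge2\e\int_s^t\Big(\lambda^2\|u\|^2+\sum_k\mu_k^2\Big(1-\frac{\lambda_2}{\mu_k}\Big)c_k^2\Big)\ge-2\e\lambda^2\int_s^tZ .
\]
Both claims follow from Gr\"onwall's lemma.
\end{proof}

\section{Decay of the Excess Energy on the Resistive Time Scale}\label{sec:rate}

Throughout this section $(M,g)$ is arbitrary. For $r>0$ we define
\[
\Lambda(r)=\min\Big(\Lambda,\ \inf\Big\{\frac{D(B)}{Q(B)}:\ B\text{ is an equilibrium},\ 0<Q(B)\le r\cH(B)\Big\}\Big).
\]
This function is non-increasing and takes values in $[\lambda_*^2,\infty]$.

\subsection{Reduction to Equilibria}

The following proposition links the dynamics to $\Lambda(r)$. It is stated on intervals of unit length in the original time $t$, because on such intervals the solutions are compact.

\begin{prop}\label{p:window}
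Let $r>0$, $0<h_0<h_1$ and $0<\kappa<\Lambda(r)$. If $\e/\nu$ is small enough, depending only on these numbers and on $(M,g)$, then every Leray--Hopf solution satisfies
\[
\cE(s+1)\le e^{-2\kappa\e}\,\cE(s)
\]
at each time $s$ for which $h_0\le\cH(s)\le h_1$ and $\cE(s)\le r\cH(s)$.
\end{prop}

\begin{proof}
Suppose that there are counterexamples $(u_n,B_n)$ with $\e_n/\nu_n\to0$, and translate time so that $s=0$. Set $\delta_n^2=\cE_n(0)\in(0,rh_1]$ and write
\[
u_n=\delta_nv_n,\qquad B_n=X_n+\delta_n\beta_n,\qquad X_n\in\cT,\quad\beta_n\perp\cT .
\]
Since $\cE_n(1)>(1-2\kappa\e_n)\delta_n^2$, inequality \eqref{eq:excess} gives
\begin{equation}\label{eq:bounds}
\int_0^1D(\beta_n)\le\kappa,\qquad\int_0^1\|v_n\|_{H^1}^2\le C\kappa\frac{\e_n}{\nu_n}\to0,\qquad 1-2\kappa\e_n\le\|v_n\|^2+Q(\beta_n)\le1\quad\text{a.e.}
\end{equation}
By Lemma \ref{l:hel}, $\cH_n(t)-\cH_n(0)\to0$ uniformly on $[0,1]$. In particular $B_n$ is bounded in $L^\infty(0,1;L^2)$.

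It follows from \eqref{eq:ck} that the $k$-th coefficient of $X_n$ or of $\beta_n$ has a time derivative bounded by $C_k(\|v_n\|+\e_n)$. This tends to zero in $L^2(0,1)$. Along a subsequence, each coefficient therefore converges uniformly to a constant, and $\delta_n\to\delta\ge0$. The first bound in \eqref{eq:bounds} controls the high modes. We conclude that $X_n\to X$ uniformly, and that $\beta_n\to\beta$ strongly in $L^2(0,1;L^2)$ and weakly in $L^2(0,1;H^1)$, where $X$ and $\beta$ do not depend on time. With $B=X+\delta\beta$ we have
\[
Q(\beta)=1,\qquad D(\beta)\le\kappa,\qquad \cH(B)\ge h_0,\qquad Q(B)=\delta^2\le r\cH(B).
\]

Since $\curl B_n-\lambda B_n=\delta_n(\curl-\lambda)\beta_n$, the momentum equation reads
\begin{equation}\label{eq:mom}
\partial_tv_n+\delta_n\dv(v_n\otimes v_n)-2\nu_n\dv\Def v_n+\nabla p_n=(\curl\beta_n-\lambda\beta_n)\times B_n .
\end{equation}
The first three terms tend to zero as distributions. The right-hand side is the product of a weakly and a strongly convergent sequence in $L^2$. Testing with divergence-free fields shows that $(\curl\beta-\lambda\beta)\times B$ is a gradient.

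If $\delta>0$, then $B$ is an equilibrium with $D(B)/Q(B)\le\kappa$. If $\delta=0$, then $X\ne0$ and $\beta\in\cK(X)$, so $\Lambda\le\kappa$. Both cases contradict $\kappa<\Lambda(r)$.
\end{proof}

\begin{lemma}\label{l:limit}
We have $\Lambda(r)\to\Lambda$ as $r\to0$. If $\Lambda<\infty$, the infimum in \eqref{eq:Lambda} is attained.
\end{lemma}

\begin{proof}
Suppose that $\Lambda(r)<\kappa<\Lambda$ for all $r>0$. Multiples of equilibria are equilibria, so there are equilibria $B_n=X_n+\delta_n\beta_n$, decomposed as above, with $\cH(B_n)=Q(\beta_n)=1$, $D(\beta_n)\le\kappa$ and $\delta_n\to0^+$. Along a subsequence, $X_n\to X\ne0$, and $\beta_n\to\beta$ weakly in $H^1$ and strongly in $L^2$. Each field $(\curl\beta_n-\lambda\beta_n)\times B_n$ is a gradient, so $\beta\in\cK(X)$. Since $Q(\beta)=1$ and $D(\beta)\le\kappa$, this is a contradiction. The same compactness, applied to a minimizing sequence in \eqref{eq:Lambda} with $\cH(X_n)=1$, proves the second claim.
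\end{proof}

\subsection{The Exact Rate near the Taylor States}

\begin{proof}[Proof of Theorem \ref{t:rate}]
\textbf{STEP 1: Upper Bound.} Let $0<\kappa<\Lambda$ and choose $r_1$ with $\kappa<\Lambda(r_1)$. If $r$ is small, Lemma \ref{l:hel} and the monotonicity of $\cE$ give $\frac12e^{-2\lambda^2\tau}\le\cH\le2$ and $\cE\le r_1\cH$ on $[0,\tau/\e]$. We apply Proposition \ref{p:window} on $\lfloor\tau/\e\rfloor$ consecutive intervals and find $\rho\le e^{-2\kappa(\tau-\e)}$ for small $\e/\nu$. Thus $\limsup\rho\le e^{-2\Lambda\tau}$.

\medskip
\textbf{STEP 2: Lower Bound.} We may assume $\Lambda<\infty$. Let $(X,b_*)$ be a minimizer in \eqref{eq:Lambda} with $\cH(X)=1$, and let $j_*=\curl b_*-\lambda b_*$. The Euler--Lagrange equation is
\begin{equation}\label{eq:EL}
D(\beta,b_*)=\Lambda\,Q(\beta,b_*)\qquad\text{for all }\beta\in\cK(X).
\end{equation}
Consider any sequence of parameters with $r\to0$ and $\e/\nu\to0$. We omit its index and let constants depend on $\tau$. Set $\delta=\min(r,\nu\e)^2$ and take a Leray--Hopf solution with datum
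\[
u_0=0,\qquad B_0=\big(1-\delta^2\cH(b_*)\big)^{1/2}X+\delta b_* .
\]
Then $\cH(0)=1$ and $\cE(0)=\delta^2\le r$. Let $b$ be the part of $B$ orthogonal to $\cT$. By \eqref{eq:excess},
\begin{equation}\label{eq:small}
\sup_t\|b\|^2+\nu\int_0^\infty\|u\|_{H^1}^2+\e\int_0^\infty\|b\|^2_{H^1}\le C\delta^2 .
\end{equation}
In particular $\int_0^{\tau/\e}\|u\|\le C\delta/\sqrt{\nu\e}$. Equation \eqref{eq:ck} then gives $B=e^{-\lambda^2\e t}X+Y+b$ on $[0,\tau/\e]$, where $Y\in\cT$ and $\|Y\|_{L^\infty}\le C\delta/\sqrt{\nu\e}$.

Equation \eqref{eq:ck} also gives
\[
\frac{d}{dt}Q(b,b_*)=\la u\times B,j_*\ra-\e D(b,b_*).
\]
Here $\la u\times X,j_*\ra=0$, because $X\times j_*$ is a gradient. Therefore
\[
\int_0^{\tau/\e}|\la u\times B,j_*\ra|\le C\int_0^{\tau/\e}\|u\|_{L^4}\|Y+b\|_{L^4}\le\frac{C\delta^2}{\nu\e}=o(\delta).
\]
By \eqref{eq:small}, a subsequence of the functions $s\mapsto b(s/\e)/\delta$ converges weakly in $L^2(0,\tau;H^1)$ to some $\beta$. It follows that $Q(b(s/\e),b_*)/\delta$ converges, boundedly and at every $s\in[0,\tau]$, to
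\[
q(s)=1-\int_0^sD(\beta,b_*),
\]
and that $q=Q(\beta,b_*)$ almost everywhere.

Now write \eqref{eq:mom} in the variable $s=\e t$. In this variable $u/\delta\to0$ in $L^2(0,\tau;H^1)$, and $B\to e^{-\lambda^2s}X$ uniformly in $L^2$. In the limit we get $\beta(s)\in\cK(X)$ for almost every $s$. By \eqref{eq:EL}, $q'=-\Lambda q$, so $q(\tau)=e^{-\Lambda\tau}$. Since $Q(b)\ge Q(b,b_*)^2$, we conclude that $\liminf\rho\ge e^{-2\Lambda\tau}$.

\medskip
\textbf{STEP 3: Ergodic Field Lines.} The zero set of a Taylor state has measure zero by unique continuation \cite{Bar99}. Let $X$ be an ergodic Taylor state, let $b\in\cK(X)$ and set $j=\curl b-\lambda b$. Then $j\times X=\nabla p$ with $p\in H^1$. Since $Xp=0$, the function $p$ is constant.

Hence $j=\sigma X$ on the invariant open set $\{X\neq0\}$, where $\sigma\in L^2_{\rm loc}$ and $X\sigma=\dv j=0$. By ergodicity $\sigma$ is constant. As $j\perp\cT$, we get $j=0$ and $b=0$. If all Taylor states are ergodic, then $\Lambda=\infty$.

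\medskip
\textbf{STEP 4: Invariant Sets.} Let $d=\dim\cT+b_1(M)$, and let $S_0,\dots,S_d$ be disjoint sets of positive volume that are invariant under a Taylor state $X$. The fields $\mathbf 1_{S_i}X$ are divergence-free and linearly independent. Some non-zero linear combination $j$ of them is orthogonal to $\cT$ and to the harmonic fields. By the Hodge decomposition, $j\in L^2_\ex$. Since $j\times X=0$, the field $b=(\curl-\lambda)^{-1}j$ is a non-zero element of $\cK(X)$, so $\Lambda<\infty$.
\end{proof}

\section{Rigidity of Equilibria near an Anosov Field}\label{sec:rigidity}

In this section $X$ is a smooth divergence-free Anosov field. For divergence-free fields, the equation $\curl(j\times B)=0$ says that the Lie bracket $[j,B]$ vanishes. Our aim is to show that a field commuting with an $H^1$ perturbation of $X$ is weakly close to a multiple of $X$.

\begin{teor}\label{t:rigid}
There is a constant $C$ such that, for all divergence-free fields $b\in H^1$ and $j\in L^2$ with $[j,X+b]=0$ in the sense of distributions,
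\[
\inf_{a\in\R}\|j-aX\|_{H^{-1}}\le C\,\|b\|_{H^1}^{1/5}\,\|j\| .
\]
\end{teor}

We first prove an estimate for the unperturbed flow, in Proposition \ref{p:comm}. It involves only commutators with operators of order zero, and for this reason it survives Sobolev perturbations, as we show in Proposition \ref{p:scalar}. We then apply it to a truncation of the component of $j$ along $X$.

\subsection{A Positive Commutator Estimate}

The next proof uses an escape function, as in the microlocal theory of Anosov flows \cite{FS}. It is related to the flux argument of Dyatlov and Zworski \cite[Lemma 2.3]{DZ}. The Lyapunov functions here and in Subsection \ref{ss:commuting} are of the type introduced by Lewowicz \cite{Lewowicz}.

\begin{prop}\label{p:comm}
There exist $P,P'\in\Psi^0$ and $C>0$ such that every $f\in L^2$ of zero mean satisfies
\begin{equation}\label{eq:comm}
\|f\|_{H^{-3/8}}^2\le|\la[X,P]f,f\ra|+|\la[X,P']f,f\ra|+C\|Xf\|_{H^{-1}}^2 .
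\end{equation}
\end{prop}

\begin{proof}
\textbf{STEP 1: Escape Function.} Let $\widehat\Phi_t(x,\xi)=(\Phi_tx,(d\Phi_t)^{-\top}\xi)$ be the lifted flow on $T^*M\setminus0$, and let $\bX$ be its generator. Set
\[
N=|\xi|^{1/4},\qquad F=\int_0^L\big(N\circ\widehat\Phi_t-N\circ\widehat\Phi_{-t}\big)\,dt,\qquad\text{so that}\qquad\bX F=N\circ\widehat\Phi_L+N\circ\widehat\Phi_{-L}-2N .
\]
The bundle $\{\xi(X)=0\}$ is dual to $TM/\R X$, so the lifted flow is uniformly hyperbolic on it. We fix $L$ so large that $\bX F\ge2N$ there. By homogeneity, $\bX F\ge N$ on a cone $\Gamma=\{|\xi(X)|\le c_0|\xi|\}$ with $c_0>0$.

Let $z=F/N$. On $\Gamma$ we have $\bX z\ge1-C|z|$, so there is $z_0>0$ with $\bX z\ge0$ on $\Gamma\cap\{|z|\le z_0\}$. Choose a smooth, odd, non-decreasing function $\Theta$ with $\Theta'(0)>0$ and $\Theta=1$ on $[z_0,\infty)$, and set
\[
G=N\,\frac{z}{\Theta(z)} .
\]
The function $G$ is smooth, homogeneous of degree $1/4$ and comparable to $N$. Moreover $F/G=\Theta(z)$, so $\bX(F/G)\ge0$ on $\Gamma$.

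For $0\le h\le1$ we define
\[
a_h=\frac{F}{1+hG},\qquad w_h=\frac{N^{1/2}}{1+hG},\qquad r_h=\frac1{|\xi|}\Big(\frac{N}{1+hG}\Big)^{1/2}.
\]
On $\Gamma$ we compute
\[
\bX a_h=\frac{\bX F+hG^2\,\bX(F/G)}{(1+hG)^2}\ge w_h^2 .
\]
Everywhere we have $|\bX a_h|+w_h^2\le CN/(1+hG)$. Hence there is $C_0$, independent of $h$, such that
\begin{equation}\label{eq:symbol}
\bX a_h+C_0\,\xi(X)^2r_h^2-w_h^2\ge0\qquad\text{on }T^*M\setminus0 .
\end{equation}

\medskip
\textbf{STEP 2: Quantization.} We cut off $a_h,w_h,r_h$ near the zero section, independently of $h$, and quantize them to obtain operators $P_h,W_h,R_h$. These families are bounded in $\Psi^{1/4}$, $\Psi^{1/8}$ and $\Psi^{-7/8}$ respectively. For each fixed $h>0$, they belong to $\Psi^0$, $\Psi^{-1/8}$ and $\Psi^{-1}$. The operator $W_1$ is elliptic of order $-1/8$, the operator $W_0$ is elliptic of order $1/8$, and $W_h\to W_0$ in $\Psi^{3/8}$ as $h\to0$.

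The family $[X,P_h]+C_0(R_hX)^*R_hX-W_h^*W_h$ is bounded in $\Psi^{1/4}$. For large $|\xi|$, its symbol is the left-hand side of \eqref{eq:symbol} modulo a bounded family in $S^{-3/4}$. The sharp G\aa rding inequality gives
\begin{equation}\label{eq:garding}
\|W_hf\|^2\le|\la[X,P_h]f,f\ra|+A_h\|Xf\|^2_{H^{-1}}+C_1\|f\|^2_{H^{-3/8}}\qquad(0<h\le1),
\end{equation}
where $A_h\ge1$ depends on $h$ and $C_1$ does not. By density, \eqref{eq:garding} holds for all $f\in L^2$.

\medskip
\textbf{STEP 3: Removal of the Lower Order Term.} We claim that \eqref{eq:comm} holds with $P=nP_1$, $P'=nP_{1/n}$ and $C=n\max(A_1,A_{1/n})$ for some integer $n$. Otherwise there are $f_n\in L^2$ of zero mean, with $\|f_n\|_{H^{-3/8}}=1$, for which the right-hand side of \eqref{eq:comm} is less than $1$. Then $Xf_n\to0$ in $H^{-1}$, and by \eqref{eq:garding} both $W_1f_n$ and $W_{1/n}f_n$ are bounded in $L^2$.

By ellipticity of $W_1$, the sequence $f_n$ is bounded in $H^{-1/8}$. A subsequence converges in $H^{-3/8}$ to some $f\ne0$ of zero mean with $Xf=0$. Since $W_{1/n}f_n\to W_0f$ as distributions, we have $W_0f\in L^2$. Thus $f\in H^{1/8}\subset L^2$, which contradicts the ergodicity of $X$.
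\end{proof}

\subsection{First Integrals of Sobolev Perturbations}

We need two classical results on $\R^3$.
\begin{itemize}
\item \emph{The DiPerna--Lions lemma} \cite[Lemma II.1]{DL}. Let $B\in H^1_{\rm loc}$ be divergence-free, let $f\in L^q_{\rm loc}$ with $2\le q<\infty$, and let $\varphi_\ell$ be a standard mollifier. Then $B\cdot\nabla(f*\varphi_\ell)-\dv(fB)*\varphi_\ell\to0$ in $L^s_{\rm loc}$ as $\ell\to0$, where $1/s=1/2+1/q$.
\item \emph{The Coifman--Meyer theorem} \cite{CM}. A bilinear Fourier multiplier whose symbol satisfies $|\partial^\alpha m(\xi,\zeta)|\le C_\alpha(|\xi|+|\zeta|)^{-|\alpha|}$ maps $L^2\times L^4$ to $L^{4/3}$. Its norm is controlled by finitely many of the $C_\alpha$.
\end{itemize}

The following estimate of Calder\'on type is a standard consequence of the second result. Such bounds have been applied to mixing by Sobolev fields in \cite{Leger}.

\begin{lemma}\label{l:CM}
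Let $P\in\Psi^0$. For every vector field $b\in H^1$ and every smooth function $f$,
\[
\|[b\cdot\nabla,P]f\|_{L^{4/3}}\le C\|b\|_{H^1}\|f\|_{L^4}.
\]
\end{lemma}

\begin{proof}
The bound is clear for smoothing operators, so we may work in $\R^3$ with a symbol of compact support in $x$. We have $[b^i\partial_i,P]=b^i[\partial_i,P]-[P,b^i]\partial_i$ with $[\partial_i,P]\in\Psi^0$. It therefore suffices to estimate $[P,a]\partial_if$ for a function $a\in H^1$. Expanding the symbol in a rapidly convergent Fourier series in $x$, we may assume that $P$ is a Fourier multiplier with symbol $\pi\in S^0$.

Let $\xi$ and $\zeta$ be the frequencies of $f$ and $a$. Let $\psi(\xi,\zeta)$ be homogeneous of degree zero and smooth away from the origin, equal to $1$ for $|\zeta|\le|\xi|/4$ and to $0$ for $|\zeta|\ge|\xi|/2$. Then
\[
\big(\pi(\xi+\zeta)-\pi(\xi)\big)\xi_i=\zeta\cdot m_1+\big(\pi(\xi+\zeta)-\pi(\xi)\big)\,\zeta\cdot m_2,
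\]
where
\[
m_1=\psi\,\xi_i\int_0^1\nabla\pi(\xi+s\zeta)\,ds,\qquad m_2=(1-\psi)\frac{\xi_i\,\zeta}{|\zeta|^2}.
\]
Both symbols satisfy the Coifman--Meyer condition. If $T_1,T_2$ are the corresponding operators, then
\[
[P,a]\partial_if=T_1(\nabla a,f)+PT_2(\nabla a,f)-T_2(\nabla a,Pf),
\]
and each term is bounded in $L^{4/3}$ by $C\|\nabla a\|\|f\|_{L^4}$.
\end{proof}

\begin{prop}\label{p:scalar}
Let $b$ be divergence-free with $\|b\|_{H^1}\le1$, and let $B=X+b$. If $f\in L^4$ and $\omega=\dv(fB)\in L^{4/3}$, then
\[
\|f-\bar f\|_{H^{-3/8}}^2\le C\Big(\|b\|_{H^1}\|f\|_{L^4}^2+\|\omega\|_{L^{4/3}}\|f\|_{L^4}+\|\omega\|_{L^{4/3}}^2\Big).
\]
\end{prop}

\begin{proof}
We may assume $\bar f=0$. By a partition of unity and the DiPerna--Lions lemma, there are smooth $f_n\to f$ in $L^4$ with $Bf_n\to\omega$ in $L^{4/3}$. We may therefore assume that $f$ is smooth as well.

Let $P\in\Psi^0$. As $B$ is divergence-free, $\la[B,P]f,f\ra=-\la Pf,\omega\ra-\la P\omega,f\ra$. Since $[X,P]=[B,P]-[b\cdot\nabla,P]$, Lemma \ref{l:CM} yields
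\[
|\la[X,P]f,f\ra|\le C\|\omega\|_{L^{4/3}}\|f\|_{L^4}+C\|b\|_{H^1}\|f\|_{L^4}^2 .
\]
Also $Xf=\omega-\dv(fb)$, so the embedding $H^1\subset L^4$ gives $\|Xf\|_{H^{-1}}\le C\|\omega\|_{L^{4/3}}+C\|b\|_{H^1}\|f\|_{L^4}$. We insert these bounds in \eqref{eq:comm}.
\end{proof}

\subsection{Commuting Fields and the Gap Inequality}\label{ss:commuting}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
The estimate is trivial if $\|b\|_{H^1}\ge1$. We may thus assume $\|j\|=1$ and $\|b\|_{H^1}\le\eta$ with $0<\eta\le1$, and prove the bound $C\eta^{1/5}$. Set $B=X+b$. We decompose tangent vectors as $v=\sigma(v)X+v_\perp$ with $v_\perp\perp X$.

\medskip
\textbf{STEP 1: Chain Rule.} We use a finite atlas in which the volume form is the Lebesgue measure. The hypothesis becomes
\[
\partial_k(B^kj^i)=j^k\partial_kB^i\in L^1 .
\]
Let $F$ be a smooth function on $TM$ with $|\partial_vF|\le C$ and $|\partial_xF|\le C|v|$ in these charts. By the DiPerna--Lions lemma, $B^k\partial_k(j^i*\varphi_\ell)\to j^k\partial_kB^i$ in $L^1_{\rm loc}$. We apply the chain rule to $F(x,j*\varphi_\ell)$ and let $\ell\to0$ to obtain
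\[
\dv\big(F(j)B\big)=B^k(\partial_{x^k}F)(j)+j^k\partial_kB^i\,(\partial_{v^i}F)(j).
\]
Let $\widetilde X=X^k\partial_{x^k}+v^k\partial_kX^i\partial_{v^i}$ be the generator of the flow $d\Phi_t$ on $TM$. The last identity implies
\begin{equation}\label{eq:chain}
\big|\dv\big(F(j)B\big)-(\widetilde XF)(j)\big|\le C\big(|b|+|\nabla b|\big)\,\big(|\partial_xF|+|v||\partial_vF|\big)(j).
\end{equation}

\medskip
\textbf{STEP 2: The Transverse Component.} By the Anosov property there is $L$ such that
\[
|(d\Phi_Lv)_\perp|+|(d\Phi_{-L}v)_\perp|\ge3|v_\perp|\qquad\text{for all }v\in TM.
\]
For $\theta>0$ let $n_\theta(v)=(\theta^2+|v_\perp|^2)^{1/2}$ and
\[
F=\int_0^L\big(n_\theta\circ d\Phi_t-n_\theta\circ d\Phi_{-t}\big)\,dt .
\]
This function satisfies the assumptions of Step 1 uniformly in $\theta$, and
\[
\widetilde XF=n_\theta\circ d\Phi_L+n_\theta\circ d\Phi_{-L}-2n_\theta\ge|v_\perp|-2\theta.
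\]
A divergence has zero integral. Integrating \eqref{eq:chain} over $M$ and letting $\theta\to0$, we find
\begin{equation}\label{eq:perp}
\|j_\perp\|_{L^1}\le C\eta .
\end{equation}

\medskip
\textbf{STEP 3: The Parallel Component.} Take $\chi\in C_c^\infty(\R;[0,1])$ equal to $1$ near $0$, and define
\[
F_1(v)=\sigma(v)\,\chi\big(\sigma(v)^2+|v_\perp|^2\big),\qquad F_m(v)=mF_1(v/m),\qquad m=\eta^{-1/3}.
\]
The function $\widetilde XF_1$ is smooth and compactly supported. It vanishes on the line bundle $\R X$, because $d\Phi_t$ maps $X$ to $X$. Since $d\Phi_t$ is linear on the fibres, it follows that $|\widetilde XF_m|\le C|v_\perp|\mathbf 1_{|v|\le Cm}$.

Let $f=F_m(j)$ and $\omega=\dv(fB)$. The definition of $F_m$ and \eqref{eq:chain} give
\[
|f|\le C|j|\mathbf 1_{|j|\le Cm},\qquad|\omega|\le C\Big(|j_\perp|+\big(|b|+|\nabla b|\big)|j|\Big)\mathbf 1_{|j|\le Cm}.
\]
Using $\|j\|=1$ and \eqref{eq:perp}, we obtain
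\[
\|f\|_{L^4}\le Cm^{1/2}=C\eta^{-1/6},\qquad\|\omega\|_{L^{4/3}}\le C\big(\eta^{3/4}m^{1/4}+\eta m^{1/2}\big)\le C\eta^{2/3}.
\]
Proposition \ref{p:scalar} then gives $\|f-\bar f\|_{H^{-3/8}}\le C\eta^{1/4}$.

It remains to compare $j$ with $fX$. We have $|j-fX|\le|j_\perp|+|j|\mathbf 1_{|j|\ge cm}$, and $L^{6/5}\subset H^{-1}$. Therefore
\[
\|j-fX\|_{H^{-1}}\le C\|j_\perp\|_{L^1}^{2/3}\|j_\perp\|^{1/3}+Cm^{-2/3}\le C\eta^{2/9}.
\]
Altogether, $\|j-\bar fX\|_{H^{-1}}\le C(\eta^{1/4}+\eta^{2/9})\le C\eta^{1/5}$.
\end{proof}

\begin{coro}\label{c:gap}
Assume \eqref{A}. Then $\Lambda(r)\ge c\,r^{-1/6}$ for all $r>0$.
\end{coro}

\begin{proof}
We have $\Lambda=\infty$ by Theorem \ref{t:rate}. Since $\Lambda(r)\ge\lambda_*^2$, it is enough to consider small $r$. Fix a Taylor state $X$, and let $B=aX+b$ be an equilibrium with $b\perp X$ and $0<Q(b)\le r\cH(B)$. Since $|\cH(b)|\le CQ(b)$, we have $a^2\cH(X)\ge\cH(B)/2$. After dividing $B$ by $a$, we may assume that $a=1$ and $Q(b)\le2r\cH(X)$.

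The field $j=\curl b-\lambda b=\curl B-\lambda B$ is divergence-free, commutes with $B$ and is orthogonal to $X$. For any $a'\in\R$, the orthogonality gives
\[
|a'|\|X\|^2=|\la j-a'X,X\ra|\le C\|j-a'X\|_{H^{-1}}.
\]
Hence Theorem \ref{t:rigid} implies $\|j\|_{H^{-1}}\le C\|b\|_{H^1}^{6/5}$. On the other hand,
\[
\|b\|^2=\la j,(\curl-\lambda)^{-1}b\ra\le C\|j\|_{H^{-1}}\|b\|.
\]
We arrive at the gap inequality $\|b\|\le C\|b\|_{H^1}^{6/5}$, that is, $Q(b)\le CD(b)^{6/5}$. Thus $D(b)/Q(b)\ge c\,Q(b)^{-1/6}\ge c\,r^{-1/6}$.
\end{proof}

\section{Complete Relaxation in Finite Time}\label{sec:complete}

We now show that the excess energy disappears in finite slow time whenever $\Lambda(r)$ grows fast enough as $r\to0$. Theorem \ref{t:main} will then follow from Corollary \ref{c:gap}.

\begin{prop}\label{p:finite}
Assume that $\lambda$ is simple and $\lambda_*>\lambda$. Let $r>0$ and let $T<\infty$ satisfy
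\begin{equation}\label{eq:T}
T>\sum_{k=0}^\infty\frac1{\Lambda(2^{-k}r)-\lambda^2}.
\end{equation}
Then \eqref{eq:conv} holds for every datum with $Z(0)>0$ and $\gamma\cE(0)\le rZ(0)$.
\end{prop}

\begin{proof}
\textbf{STEP 1: Extinction of the Excess Energy.} By Lemma \ref{l:cone}, for small $\e/\nu$ the function $Z$ stays positive and $y=\gamma\cE/Z$ is non-increasing, with $y(0)\le r$. Since $Z\le\gamma\cH$, we have $\cE\le y\cH$, and
\[
\gamma^{-1}e^{-2\lambda^2T}Z(0)\le\cH(t)\le E_0/\lambda\qquad\text{for }0\le t\le T/\e .
\]
By \eqref{eq:T} we can choose $\tau_k>0$ with $\sum\tau_k\le T$ and $\lambda^2+1/\tau_k<\Lambda(2^{-k}r)$. Put $t_0=0$ and $t_k=(\tau_0+\dots+\tau_{k-1})/\e$.

Fix an integer $n$. We take $\e/\nu$ so small that, for each $k<n$, we have $\e\le\tau_k$ and Proposition \ref{p:window} applies with the parameters $2^{-k}r$ and $\kappa=\lambda^2+1/\tau_k$ and with the above bounds on $\cH$. Suppose that $y(t_k)\le2^{-k}r$ for some $k<n$. Proposition \ref{p:window} and Lemma \ref{l:cone} give
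\[
y(s+1)\le e^{-2\e/\tau_k}y(s)\qquad\text{for }t_k\le s\le t_{k+1}.
\]
The interval $[t_k,t_{k+1}]$ contains at least $\tau_k/(2\e)$ consecutive unit intervals, so $y(t_{k+1})\le e^{-1}y(t_k)\le2^{-k-1}r$. By induction, $y(T/\e)\le2^{-n}r$. As $n$ is arbitrary, the quantity $\cE_T=\cE(T/\e)$ tends to zero with $\e/\nu$, uniformly over the solutions.

\medskip
\textbf{STEP 2: The Dynamics after Time $T$.} Write $B=a(t)X+b$, where $X\in\cT$, $\cH(X)=1$ and $b\perp X$. At all times $\lambda_2\cH(B)-\|B\|^2\ge Z>0$, whereas $\lambda_2\cH(b)\le\|b\|^2$. Hence the continuous function $a$ never vanishes, and we choose the sign of $X$ so that $a>0$. Then $X_T=\cH(T/\e)^{1/2}X$. From $|a-\cH^{1/2}|^2\le|a^2-\cH|=|\cH(b)|\le C\cE$ we deduce
\[
\|u\|+\|B-\cH^{1/2}X\|\le C\cE^{1/2}.
\]
For $\tau\ge T$, Lemma \ref{l:cone} gives $\cE(\tau/\e)\le e^{-2\lambda_*^2(\tau-T)}\cE_T$. Applying Lemma \ref{l:hel} on consecutive intervals of length $1/\e$, the last one possibly shorter, we find
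\[
\big|e^{2\lambda^2(\tau-T)}\cH(\tau/\e)-\cH(T/\e)\big|\le C\sum_{k\ge0}e^{-2(\lambda_*^2-\lambda^2)k}\,\cE_T\le C\cE_T .
\]
These three estimates bound the supremum in \eqref{eq:conv} by $Ce^{\lambda^2T}\cE_T^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $E_0=\lambda\cH_0$, then $\cE\equiv0$ and Step 2 above applies with $T=0$. Otherwise take
\[
r=\gamma\,\frac{E_0-\lambda\cH_0}{\lambda_2\cH_0-E_0}.
\]
Since $\Lambda(\cdot)\ge\lambda_*^2>\lambda^2$, Corollary \ref{c:gap} gives
\[
\Lambda(2^{-k}r)-\lambda^2\ge(1-\lambda^2/\lambda_*^2)\,\Lambda(2^{-k}r)\ge c\,2^{k/6}r^{-1/6}.
\]
The series in \eqref{eq:T} is thus less than $Cr^{1/6}$, and Proposition \ref{p:finite} yields \eqref{eq:conv}. Estimate \eqref{eq:helT} is a special case of Lemma \ref{l:hel}.
\end{proof}

\subsection{The Flat Torus with a Mean Field}

On the flat torus, a field with non-zero mean $\overline B$ has no vector potential. The mean is conserved, and the state of least energy is the constant field $\overline B$. Its field lines are ergodic for almost every $\overline B$, and the same mechanism operates with a much simpler gap inequality. Leray--Hopf solutions are defined as before, with $B-\overline B\in L^2_\ex$.

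\begin{prop}\label{p:torus}
Let $M=(\R/2\pi\mathbb Z)^3$, and suppose that $|\overline B\cdot k|\ge c|k|^{-n}$ for all $k\in\mathbb Z^3\setminus\{0\}$. There is a constant $C$ such that, for every datum $(u_0,\overline B+b_0)$ with $(u_0,b_0)\in L^2_\sigma\times L^2_\ex$, and for $T=C(\|u_0\|^2+\|b_0\|^2)^{1/(n+3)}$, we have
\[
\sup_{t\ge T/\e}\big(\|u(t)\|+\|B(t)-\overline B\|\big)\longrightarrow0\qquad\text{as }\e/\nu\to0,
\]
uniformly over all Leray--Hopf solutions.
\end{prop}

\begin{proof}
Write $B=\overline B+b$ and set $\lambda=0$, so that $Q=\|b\|^2$, $D=\|\curl b\|^2$ and $\cE=\|u\|^2+\|b\|^2$. Then \eqref{eq:excess} is the energy inequality. Define $\Lambda$ with $X=\overline B$, and define $\Lambda(r)$ with $\cH$ replaced by the constant $1$. With this replacement, Proposition \ref{p:window} holds with the same proof, in which $X_n=\overline B$.

Linearized equilibria satisfy $\overline B\cdot\nabla b=0$, so $\Lambda=\infty$. For an equilibrium, $\overline B\cdot\nabla b+\dv(b\otimes b)$ is a gradient. Hence $|\overline B\cdot k||\widehat b(k)|\le C|k|\|b\|^2$, which gives $\|b\|_{H^{-n-3}}\le C\|b\|^2$. By interpolation,
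\[
\|b\|^{n+4}\le\|b\|_{H^{-n-3}}\|b\|_{H^1}^{n+3}\le C\|b\|^2\|b\|_{H^1}^{n+3}.
\]
Therefore $\Lambda(r)\ge cr^{-1/(n+3)}$. The iteration in Step 1 of Proposition \ref{p:finite}, with $y=\cE$ and $r=\cE(0)$, gives the result.
\end{proof}

\section{Construction of Metrics and Relaxation of Large Data}\label{sec:metrics}

This section proves Theorem \ref{t:large}. Let $\alpha$ be a contact form with Reeb field $R$. Choose a metric $g'$ on $\ker\alpha$ with area form $d\alpha$, extend it by $g'(R,\cdot)=0$, and set
\[
g_K=K^{-2}\big(\alpha\otimes\alpha+Kg'\big),\qquad K\ge1 .
\]
Up to scaling, this is the deformation used by Peralta-Salas and Slobodeanu \cite{PS} to turn Reeb fields of Sasakian manifolds into energy minimizers.

The volume form of $g_K$ is $K^{-2}\alpha\wedge d\alpha$, so the divergence and the space $L^2_\ex$ do not depend on $K$. Write $B=\alpha(B)R+B_\perp$ and $S_KB=\alpha(B)R+KB_\perp$. Then
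\begin{equation}\label{eq:curlK}
\curl_{g_K}B=\curl_{g_1}(S_KB),\qquad\la B,B'\ra_{g_K}=K^{-4}\la S_KB,B'\ra_{g_1}.
\end{equation}
In particular $\curl_{g_K}R=R$, and orthogonality to $R$ does not depend on $K$.

\begin{prop}\label{p:metrics}
Suppose that $R$ is ergodic. For large $K$, the metric $g_K$ has $\lambda=1$ and $\cT=\R R$, and $\lambda_*\to\infty$ as $K\to\infty$. If $R$ is Anosov, there are $c,n>0$ such that, for all large $K$ and all $r>0$,
\[
\lambda_*\ge c\log K\qquad\text{and}\qquad\Lambda(r)\ge c\,K^{-n}r^{-1/6}.
\]
\end{prop}

\begin{proof}
In the first two steps, all norms and the helicity refer to $g_1$. Constants do not depend on $K$.

\medskip
\textbf{STEP 1: The Ergodic Case.} Let $Y\in L^2_\ex$ satisfy $Y\perp R$ and $\curl_{g_K}Y=\mu Y$, and normalize it by $\la S_KY,Y\ra=1$. By \eqref{eq:curlK}, $S_KY/\mu$ is a vector potential of $Y$. Thus
\[
\cH(Y)=1/\mu,\qquad\|Y\|\le1,\qquad\|Y_\perp\|\le K^{-1/2}.
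\]
Every weak limit of such fields as $K\to\infty$ is divergence-free and of the form $fR$, with $f\in L^2$ of zero mean. Then $Rf=0$, so $f=0$ by ergodicity. Since $\cH$ is weakly continuous on bounded sets, $|\mu|\to\infty$ uniformly over these eigenfields. This proves the first assertion.

\medskip
\textbf{STEP 2: A Logarithmic Spectral Gap.} Let $R$ be Anosov and let $Y$ be as above. The smooth function $f=\alpha(Y)$ has zero mean and $\|f\|\le1$. It satisfies $Rf=-\dv Y_\perp$, so $\|Rf\|_{H^{-1}}\le CK^{-1/2}$.

For $L\ge1$ set $f_L=L^{-1}\int_0^Lf\circ\Phi_t\,dt$. Then $\|f_L\|\le1$ and $\|Rf_L\|\le2/L$. For $P\in\Psi^0$ we have $|\la[R,P]f_L,f_L\ra|\le C\|Rf_L\|\|f_L\|$, so Proposition \ref{p:comm} gives $\|f_L\|^2_{H^{-1/2}}\le C/L$. Composition with $\Phi_t$ has norm at most $Ce^{Ct}$ on $H^{-1}$. Hence
\[
\|f-f_L\|^2_{H^{-1/2}}\le2\|f-f_L\|_{H^{-1}}\le Ce^{CL}K^{-1/2}.
\]
Taking $L=c\log K$ with $c$ small, we conclude that
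\[
|\mu|^{-1}=|\cH(Y)|\le C\|Y\|_{H^{-1/2}}^2\le C\|f\|^2_{H^{-1/2}}+C/K\le C/\log K .
\]

\medskip
\textbf{STEP 3: The Constant in the Gap Inequality.} We check that, for the metric $g_K$ and the field $X=R$, the proof of Corollary \ref{c:gap} loses only a fixed power of $K$.

In a fixed atlas, $g_K$, its inverse and their derivatives are $O(K^2)$. The Ricci curvature of $g_K$ is therefore bounded by a power of $K$, and the $L^2$, $H^1$ and $H^{-1}$ norms of $g_K$ and $g_1$ are equivalent up to such powers. The same is true of the two helicities of $R$.

Now work in $g_K$, with $K$ so large that $\lambda_*\ge2$, and let $b\in H^1_\ex$ be orthogonal to $R$. The eigenfield expansion shows that $|\cH(b)|\le Q(b)$ and $\|b\|\le\|\curl b\|$. It also shows that, with absolute constants, $Q(b)$ is comparable to $\|b\|^2$, while $D(b)$ and $\|\curl b-b\|^2$ are comparable to $\|\curl b\|^2$. Bochner's formula $\|\nabla b\|^2=\|\curl b\|^2-\int\operatorname{Ric}(b,b)$ compares the last quantity with $\|b\|_{H^1}^2$, up to a power of $K$.

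The only other constant in the proof comes from Theorem \ref{t:rigid}. The hypotheses of that theorem are the same for all the metrics $g_K$, so we apply it in the fixed metric $g_1$ and then convert the norms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:large}]
By Proposition \ref{p:metrics}, $g_K$ satisfies \eqref{A} for large $K$. To see that \eqref{A} is open, identify $B$ with the exact two-form $i_B\mathrm{vol}_g$. The helicity is then a compact quadratic form that does not depend on $g$. The numbers $1/\mu_k$ are its eigenvalues relative to the $L^2$ product, which depends continuously on $g$. Hence the first two conditions in \eqref{A} are open, and the normalized Taylor state varies continuously in $L^2$. By elliptic regularity it varies continuously in $C^1$, so it remains Anosov.

For the second assertion, take $g=g_K$ with $K$ so large that $\lambda_*\ge2$ and $\gamma\ge2N$. Recall that $\lambda=1$. If $0<E_0\le N\cH_0$, then $Z(0)\ge\gamma\cH_0/2$ and $\gamma\cE(0)\le2NZ(0)$. We can thus use Proposition \ref{p:finite} with $r=2N$. By Proposition \ref{p:metrics},
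\[
\Lambda(2^{-k}r)-1\ge c\max\big\{(\log K)^2,\ K^{-n}N^{-1/6}2^{k/6}\big\}.
\]
We split the series in \eqref{eq:T} at $k=6(n+1)\log_2K$ and find that \eqref{eq:conv} holds with
\[
T=\frac C{\log K}+\frac{CN^{1/6}}K .
\]
Finally, Lemma \ref{l:hel} gives $|\cH(t)-\cH_0|\le(2T+3N\sqrt T)\cH_0$ for $t\le T/\e$. This is at most $\theta\cH_0$ when $K$ is large.
\end{proof}

\section{Further Discussion and Conclusion}\label{sec:end}

On the resistive time scale, relaxation towards a Taylor state depends on the field lines of that state. When they have many invariant sets, there are many linearized equilibria and part of the excess energy decays at a finite rate. This agrees with the slow dynamics found in \cite{CSV}. Under hypothesis \eqref{A}, the partial helicities leave no trace after a finite slow time, and every Leray--Hopf solution with $E_0<\lambda_2\cH_0$ follows the state that Taylor's theory predicts.

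We have not proved the strongest form of that prediction, in which a \emph{fixed} datum in a \emph{fixed} geometry relaxes in a time $o(1/\e)$. Our time $T$ is small either because the excess energy is small or, in Theorem \ref{t:large}, because the spectral gap is large. In the second case Ohmic diffusion alone would make the excess energy small, and the content of the theorem is that it vanishes in the limit. By Proposition \ref{p:finite}, any $T>0$ would be admissible near the Taylor states if they were isolated in $L^2$ among $H^1$ equilibria. We do not know whether this can happen. In flat space, a small Hill vortex in a uniform stream shows that an equilibrium can carry localized defects of small $H^1$ norm.

Several other questions remain. Proposition \ref{p:window} rests on compactness and gives no rate in $\e/\nu$. We have not treated domains with boundary, where a Taylor state need not satisfy the resistive boundary conditions. Finally, the lower bound in Theorem \ref{t:rate} uses perturbations that shrink with $\e$. For perturbations of fixed size of a Taylor state with both chaotic regions and magnetic surfaces, the three-dimensional counterpart of the effective equation of \cite{CSV} remains to be found.

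\end{document}
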